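\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\length}{length}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{theoremA}{Theorem}
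\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Lifting F-split varieties with isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a projective $F$-split Calabi--Yau or Fano variety with isolated complete intersection singularities lifts to the Witt vectors when the characteristic is odd and at least the dimension. More generally, we lift every projective local complete intersection in this range which has a Frobenius splitting whose divisor has simple normal crossings away from finitely many points. No assumption is made on crystalline cohomology.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A guiding expectation in positive characteristic is that varieties whose Frobenius splits behave like complex varieties. Every $F$-split variety lifts modulo $p^2$ (see \cite{Zda18,AZ21}), and it is a well-known open problem whether a normal projective $F$-split variety lifts to characteristic zero.

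The answer is positive for surfaces \cite{BBKW24}. In higher dimensions, most of what is known concerns smooth varieties. Smooth $F$-split Fano varieties lift by Petrov's Akizuki--Nakano vanishing \cite{Pet25}. Brantner and Taelman lifted smooth Calabi--Yau varieties under hypotheses which include the torsion-freeness of certain $p$-adic cohomology groups \cite{BT24}, and Takamatsu lifted smooth quasi-$F$-split strict Calabi--Yau $d$-folds in odd characteristic $p\geq d-1$ \cite{Tak26}. In the singular case, Kawakami recently showed that $F$-split Fano threefolds with isolated complete intersection singularities lift \cite[Corollary F]{Kaw26}.

In this article we solve the problem, in odd characteristic $p\geq d$, for $d$-dimensional Calabi--Yau and Fano varieties with arbitrary isolated complete intersection singularities. Both cases follow from a statement about the divisor of a splitting, which may have isolated singularities as well.

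\begin{definition}\label{def:almost}
Let $X$ be a variety and let $D_1,\ldots,D_r$ be nonzero effective Cartier divisors on $X$, where $r\geq 0$. We say that $(X;D_1,\ldots,D_r)$ is \emph{almost snc} if
\begin{enumerate}
\item $X$ is a local complete intersection, and
\item away from a finite set, $X$ and all the $D_i$ are smooth, and the $D_i$ meet transversally.
\end{enumerate}
\end{definition}

Throughout, $k$ is an algebraically closed field of characteristic $p>2$. Our main result is the following.

\begin{theoremA}[see Subsection \ref{ss:proofA}]\label{thm:A}
Let $X$ be a projective variety over $k$ of dimension $d$, where $2\leq d\leq p$, and let $(X;D_1,\ldots,D_r)$ be almost snc. Suppose that for some $e>0$ the map $\cO_X\to F^e_*\cO_X$ has a splitting with divisor $\sum a_iD_i$, for integers $a_i\geq 0$.

Then $X$ lifts to a flat projective scheme over $W(k)$ on which every $D_i$ lifts to a relative effective Cartier divisor. The lift can be chosen so that any given finite set of line bundles on $X$ extends to it.
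\end{theoremA}

\noindent The divisor of a splitting is recalled in Subsection \ref{ss:splittings}. In the next two theorems, the hypothesis on this divisor can be verified.

\begin{theoremA}[see Subsection \ref{ss:applications}]\label{thm:B}
Let $X$ be a projective variety over $k$ of dimension $d$, where $2\leq d\leq p$, with isolated complete intersection singularities. Then $X$ lifts to a flat projective scheme over $W(k)$ in each of the following cases:
\begin{enumerate}
\item $X$ is $F$-split and $K_X\equiv 0$,
\item $X$ is $F$-split and $-K_X$ is ample,
\item some nonzero $D\in|-K_X|$ is $F$-split and has isolated singularities.
\end{enumerate}
\end{theoremA}

\begin{theoremA}[see Subsection \ref{ss:applications}]\label{thm:C}
Let $X$ be a projective $F$-split threefold over $k$ with isolated complete intersection singularities. If $|-mK_X|$ is base point free for some $m>0$ prime to $p$, then $X$ lifts to a flat projective scheme over $W(k)$.
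\end{theoremA}

The problem for arbitrary normal $F$-split varieties remains open. Our results also do not contain \cite{Pet25,Tak26,Kaw26}, which allow smaller primes for the varieties they treat.

In characteristic zero, the counterparts of Theorem \ref{thm:A} are the extensions of the Bogomolov--Tian--Todorov theorem to terminal threefolds \cite{Nam94} and to snc pairs \cite{KKP08}. As in that setting, we detect obstructions by pairing cohomology classes with a volume form. The difficulty is that the Hodge--de Rham spectral sequence of a singular variety need not degenerate, and that its crystalline cohomology need not even be finitely generated \cite{Bha14}.

We attach to the splitting a crystalline complex $\cK$ with coefficients in a lift of $\omega_X$. Its local cohomology at the singular points vanishes in degrees less than $d$. This allows the length count of Fontaine--Messing and Kato \cite{FM87,Kat87} to be carried out in the single degree $d-1$, using the Cartier operator on the snc locus only (Theorem \ref{thm:degeneration}). Local cohomology is also used to control Cartier operators at singular points in \cite[Subsection 3.1]{KW26}. We then show that the obstructions to lifting are periods of torsion classes in $H^d(X,\cK)$. Given one lift modulo $p^{s+1}$, the length count implies that the relevant periods can be prescribed independently. By making them vanish, we construct a possibly different lift modulo $p^{s+2}$.

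\section{Preliminaries}

\subsection{Notation and terminology}
We adopt the following conventions.
\begin{itemize}
\item Varieties over $k$ are integral. We set $W\coloneqq W(k)$ and $W_n\coloneqq W/p^n$. Recall that $W_n$ is an injective module over itself.
\item A $k$-scheme $X$ is \emph{$F$-split} if $\cO_X\to F_*\cO_X$ splits globally.
\item For a $W$-scheme $P$, we write $P_n\coloneqq P\otimes_WW_n$.
\item We write $H^i(\mathcal F)$ for the hypercohomology on $X$ of a complex of sheaves $\mathcal F$. Sheaves on nil-thickenings of $X$ are regarded as sheaves on $X$.
\item For $q=p^e$, we set $\bZ_q\coloneqq W(\mathbb F_q)$.
\end{itemize}

\subsection{Splittings and Cartier operators}\label{ss:splittings}
Let $X$ be a normal projective Gorenstein variety of dimension $d$ and let $q=p^e$. By duality, maps $\psi\colon F^e_*\cO_X\to\cO_X$ correspond to sections $\sigma\in H^0(\omega_X^{1-q})$. We call $\psi$, or $\sigma$, a \emph{splitting} if $\psi(1)=1$, and we call $\operatorname{div}(\sigma)$ its \emph{divisor}. The coefficients of this divisor are at most $q-1$. If $X$ is $F$-split, then a general section of $\omega_X^{1-q}$ is a scalar multiple of a splitting.

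The map $\omega_X\to F^e_*\omega_X$ given by $\nu\mapsto\sigma\nu^q$ is dual to $\psi$. A splitting is surjective on cohomology, and so by Serre duality
\begin{equation}\label{eq:bijective}
\nu\mapsto\sigma\nu^q\ \text{ induces a bijection of } H^i(\omega_X)\ \text{ for every } i.
\end{equation}

We use the following twisted form of the Cartier isomorphism.

\begin{lemma}[{\cite[Lemma 3.3]{Har98}}]\label{lem:Cartier}
Let $U$ be a smooth variety, let $D=\sum D_i$ be a reduced snc divisor, and let $N$ be a line bundle. Let $C=\sum c_iD_i$ with integers $0\leq c_i\leq p-1$, and equip $(F^*N)(C)$ with its natural logarithmic connection. Then the inverse Cartier operator
\[
C^{-1}\colon N\otimes\Omega^i_U(\log D)\to\cH^i\big((F^*N)(C)\otimes\Omega^\bullet_U(\log D)\big),
\]
which sends $\nu\otimes\dlog x_1\wedge\dots\wedge\dlog x_i$ to the class of $\nu^p\otimes\dlog x_1\wedge\dots\wedge\dlog x_i$, is bijective.
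\end{lemma}

\subsection{Divided power envelopes}\label{ss:PD}
Let $P$ be a smooth $W$-scheme and let $X\subseteq P_1$ be a closed local complete intersection. By a \emph{lift} $X_n$ we shall mean a closed subscheme of $P_n$ which is flat over $W_n$ and reduces to $X$. Its ideal $I_n\subseteq\cO_P$ is locally of the form $(p^n,f_1,\ldots,f_c)$, where $p,f_1,\ldots,f_c$ is a regular sequence. We denote by $X_n^{[1]}$ the first infinitesimal neighbourhood of $X_n$ in $P_n$, which is flat over $W_n$, and we set $X^{[1]}\coloneqq X_1^{[1]}$.

Let $\cD$ be the $p$-adically completed divided power envelope of $X$ in $P$, with divided powers compatible with those on $pW$. Set $\cD_n\coloneqq\cD/p^n$. The ideal of $X$ in $\cD_n$ is a nil ideal. Locally, $\cD$ is also the completed envelope of $(f)=(f_1,\ldots,f_c)$, and we write $J_f^{[i]}$ for the resulting divided power filtration. The following facts are standard (see \cite[Section 3]{BO78} and \cite[Section 3.3]{Bha12}).
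\begin{itemize}
\item[(D1)] $\cD$ is $p$-torsion-free, and $\cD_1$ is a free module over $\cO_{P_1}/(f_1^p,\ldots,f_c^p)$.
\item[(D2)] $\cD/J_f^{[2]}=\widehat\cO_P/(f)^2$, and $J_f^{[i]}/J_f^{[i+1]}$ is finite free over $\widehat\cO_P/(f)$.
\end{itemize}
In particular, if $J\subseteq\cD_n$ is the ideal of $X_n$, then $J^{[i]}=J_f^{[i]}/p^n$ is flat over $W_n$, and $\cD_n/J^{[2]}=\cO_{X_n^{[1]}}$. Finally, we note that
\begin{equation}\label{eq:factorial}
p^l/l!\in p^iW\qquad\text{whenever } i\leq l \text{ and } i\leq p-1.
\end{equation}

\section{The crystalline complex of a splitting}

From now on, until Subsection \ref{ss:applications}, we work under the hypotheses of Theorem \ref{thm:A}. Let $\sigma$ be the splitting and let $q=p^e$. Let $\Sigma$ be the finite set from Definition \ref{def:almost}, and set $U\coloneqq X\smallsetminus\Sigma$ and $D\coloneqq\sum D_i$. Note that $X$ is normal and Gorenstein.

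\subsection{Construction}\label{ss:construction}
By Bertini's theorem, we may add general very ample divisors to the list $D_1,\ldots,D_r$, with coefficient $a_i=0$. Thus we may assume that the line bundles which we wish to lift are integral combinations of the $D_i$. After adding one more divisor and renumbering, we may also assume that
\[
H_1\coloneqq D_1\qquad\text{and}\qquad H_i\coloneqq D_1+D_i\quad(2\leq i\leq r)
\]
are very ample and have no higher cohomology.

Set $h_i\coloneqq h^0(\cO_X(H_i))$ and let $\cL_1,\ldots,\cL_r$ be the hyperplane bundles on $\prod_i\bP^{h_i-1}_W$. Let $P$ be the total space of
\[
\cL_1\oplus\bigoplus_{i\geq2}(\cL_i\otimes\cL_1^{-1}),
\]
and let $E_i\subseteq P$ be the divisor where the $i$-th fibre coordinate vanishes. The linear systems $|H_i|$ and the equations of the $D_i$ give a closed immersion $X\subseteq P_1$ with $E_i|_X=D_i$. All lifts $X_n$ will be taken inside $P$.

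The $W$-scheme $P$ is smooth, quasi-projective, and toric. Hence it has a Frobenius lift $\varphi$ with $\varphi^*E_i=pE_i$. We write $\Omega^a\coloneqq\Omega^a_{P/W}(\log\sum E_i)$. In the Euler sequence
\[
0\to\Omega^1\to\bigoplus_i(\cL_i^{-1})^{\oplus h_i}\oplus\cO_P^{\oplus r}\to\operatorname{Pic}(P)\otimes\cO_P\to0,
\]
the summand $\cO_P^{\oplus r}$ maps isomorphically onto the last term, because the $E_i$ form a basis of $\operatorname{Pic}(P)$. Thus $\Omega^1\cong\bigoplus(\cL_i^{-1})^{\oplus h_i}$, and Serre duality gives
\begin{equation}\label{eq:vanishing}
H^{d-1}(\omega_X\otimes\Omega^1|_X)=0.
\end{equation}

Let $\cD$ be the envelope of $X$ in $P$. The map $\varphi$ extends to $\cD$. Set $A\coloneqq\sum a_iE_i$. Multiplication by $\sigma$ is an isomorphism $\omega_X^{q-1}\cong\cO_X(-A|_X)$, and the kernel of $\cD_n^\times\to\cO_X^\times$ is uniquely divisible by $q-1$. Hence $\omega_X$ and this isomorphism lift, uniquely up to unique isomorphism, to an invertible $\cD$-module $\cN^{(0)}$ with
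\[
(\cN^{(0)})^{\otimes(q-1)}\cong\cD\otimes\cO_P(-A).
\]
The natural logarithmic connection on the right-hand side is induced by a unique connection on $\cN^{(0)}$, which is integrable.

Write $a_i=\sum_{j=0}^{e-1}c_{ij}p^{e-1-j}$ with $0\leq c_{ij}\leq p-1$, and define modules with connection
\[
\cN^{(j+1)}\coloneqq\varphi^*\cN^{(j)}\otimes\cO_P\Big(\sum_ic_{ij}E_i\Big)\qquad(0\leq j<e).
\]
Then $\cN^{(e)}=\varphi^{e*}\cN^{(0)}\otimes\cO_P(A)$, which is identified with $\cN^{(0)}$ by uniqueness. We obtain de Rham complexes and Frobenius-semilinear maps
\[
\cK^{(j)}\coloneqq\cN^{(j)}\otimes\Omega^\bullet,\qquad\varphi\colon\cK^{(j)}\to\cK^{(j+1)}\qquad(j\in\bZ/e).
\]
We set $\cK_n^{(j)}\coloneqq\cK^{(j)}/p^n$, we omit the superscript when $j=0$, and we write $\Phi\coloneqq\varphi^e\colon\cK\to\cK$. On the quotient $\omega_X$ of $\cK_1$, the map $\Phi$ is $\nu\mapsto\sigma\nu^q$. Moreover, $\varphi$ is divisible by $p$ on $\Omega^1$ and on the ideal of $X$ in $\cD$, and so
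\begin{equation}\label{eq:kills}
\Phi\ \text{ annihilates the kernel of }\ \cK_1\to\omega_X.
\end{equation}

\subsection{The trace map}
We would like to lift the isomorphism $H^d(\omega_X)\cong k$ to $H^d(\cK)$. To this end, we twist by a character of the fundamental group. The argument is modelled on the construction of dualising modules for profinite groups \cite[Chapter I]{Ser97}.

The ring $\cD_n$ has the same \'etale site as $X$. Thus, given a $\bZ_q$-local system $L$ of rank one, we may replace each $\cN^{(j)}$ by $\cN^{(j)}\otimes_{\bZ_q}L$, where $\bZ_q$ acts on $\cN^{(j)}$ through the $j$-th power of Frobenius. The connections and the maps $\varphi$ are retained. If $L/p$ is trivial, then nothing changes modulo $p$.

\begin{proposition}\label{prop:trace}
After twisting by such an $L$ with $L/p$ trivial, there exist $W$-linear maps $\tau_n\colon H^d(\cK_n)\to W_n$ with the following properties:
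\begin{enumerate}
\item they commute with the reductions $\cK_{n+1}\to\cK_n$ and with $p\colon\cK_n\to\cK_{n+1}$,
\item $\tau_n$ vanishes on the kernel of $\Phi$,
\item $H^d(\cK_1)\to H^d(\omega_X)$ is surjective, and $\tau_1$ is its composition with an isomorphism $t_1\colon H^d(\omega_X)\to k$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a finite local system $V$ of $\bZ_q$-modules, set
\[
T^i(V)\coloneqq\varinjlim_\Phi H^i(\cK\otimes_{\bZ_q}V).
\]
This is a $W$-module with a bijective semilinear action of $\Phi$. As $\cK$ is $p$-torsion-free, short exact sequences in $V$ yield long exact sequences. If $pV=0$, then $T^i(V)=\varinjlim_\Phi H^i(\omega_X\otimes V)$ by \eqref{eq:kills}. Hence $T^i=0$ for $i>d$, and $T^d$ is right exact.

Set $\Lambda_n\coloneqq\bZ_q/p^n$. Let $X_G\to X$ run over the pointed connected finite \'etale Galois covers, with $G$ the Galois group. The pullback of $\sigma$ splits $X_G$, and so \eqref{eq:bijective} gives
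\[
T^i(\Lambda_1[G])=H^i(X_G,\omega_{X_G})=H^{d-i}(X_G,\cO_{X_G})^\vee.
\]
For $G'\to G$, the surjection $\Lambda_1[G']\to\Lambda_1[G]$ induces the dual of pullback. This is an isomorphism for $i=d$. For $i=d-1$ it is zero when $G'$ is large enough. Indeed, Frobenius is bijective on $H^1(X_G,\cO_{X_G})$, so this space is spanned by classes of \'etale $\bZ/p$-torsors.

By right exactness, the $T^d(\Lambda_n[G])$ are cyclic $W_n$-modules with surjective transition maps. Thus they stabilise for large $G$. It follows that the first map in the exact sequence
\[
T^{d-1}(\Lambda_1[G])\to T^d(\Lambda_{n-1}[G])\xrightarrow{p}T^d(\Lambda_n[G])\to k\to0
\]
is zero for large $G$. By induction, $T^d(\Lambda_n[G])\cong W_n$ for large $G$.

The right action of $G$ on this module commutes with $\Phi$, so it is given by a character $\chi_n\colon G\to\Lambda_n^\times$. These characters are compatible, and $\chi_1$ is trivial. Let $L_n$ be the largest quotient of $\Lambda_n[G]$ on which the right action is through $\chi_n$. It is free of rank one over $\Lambda_n$, and $T^d(L_n)\cong W_n$ by right exactness. Take $L\coloneqq\varprojlim L_n$, choose compatible generators of the $T^d(L_n)$, and let $\tau_n$ be the natural map to the colimit. Properties (1) and (2) are clear. By \eqref{eq:kills}, the bijection $\Phi$ of $H^d(\omega_X)$ factors through $H^d(\cK_1)$, and (3) follows.
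\end{proof}

We make this twist once and for all. The limit $\tau\colon H^d(\cK)\to W$ of the $\tau_n$ vanishes on torsion classes.

\subsection{Degeneration below the middle degree}
The next theorem is the only place where we use that $d\leq p$ and that the non-snc locus is finite.

\begin{theorem}\label{thm:degeneration}
Let $X_{m+1}$ be a lift of $X$, where $m\geq1$, and let $X_m$ be its reduction. Then the restriction map
\[
H^{d-1}(\cK_m)\to H^{d-1}\big(\cN|_{X_m^{[1]}}\big)
\]
is surjective.
\end{theorem}

\begin{proof}
Let $J\subseteq\cD_m$ be the ideal of $X_m$. Let $\Fil^i\cK_m^{(j)}$ be the subcomplex whose term in degree $a$ is $J^{[i-a]}\cN^{(j)}\otimes\Omega^a$. Its terms are flat over $W_m$, and its reduction modulo $p$ is the analogous complex $\Fil^i\cK^{(j)}_1$ defined by $X$. We begin with three observations.

First, restriction gives quasi-isomorphisms
\begin{equation}\label{eq:Poincare}
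\Fil^i\cK_1^{(j)}|_U\to\cN^{(j)}|_U\otimes\Omega_U^{\geq i}(\log D).
\end{equation}
Indeed, \'etale locally along $U$ the pair $(P_1,\sum E_i)$ is the product of $(U,D)$ with an affine space. Moreover, $\cN^{(j)}/p$ has a generator $\nu$ with $\nabla\nu=\nu\otimes\sum\alpha_l\dlog x_l$, where $x_l$ is an equation of $E_l$ and $\alpha_l\in\mathbb F_p$. Thus \eqref{eq:Poincare} is the filtered Poincar\'e lemma for a divided power polynomial algebra \cite[Section 6]{BO78}.

Second, we have
\begin{equation}\label{eq:depth}
H^b_\Sigma(\gr^i\cK_1^{(j)})=H^b_\Sigma(\Fil^i\cK_1^{(j)})=0\qquad\text{for } b<d \text{ and } i\geq0.
\end{equation}
To see this, note that $\cO_X$ and $\cO_{P_1}/(f_1^p,\ldots,f_c^p)$ are Cohen--Macaulay of dimension $d$. By (D1) and (D2), the sheaf $\cD_1$ and the graded pieces of its divided power filtration have no local cohomology along $\Sigma$ in degrees less than $d$. By induction, neither do the steps of this filtration. As our complexes sit in nonnegative degrees, \eqref{eq:depth} follows.

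Third, $H^{d-1}(\Fil^i\cK_m^{(j)})$ has finite length for $0\leq i\leq d$. Indeed, $\Fil^{d+1}\cK_1^{(j)}$ is acyclic on $U$, so \eqref{eq:depth} and d\'evissage give $H^{d-1}(\Fil^{d+1}\cK_m^{(j)})=0$. The quotient $\Fil^i/\Fil^{d+1}$ is a bounded complex whose terms are coherent with proper support.

Now set $w\coloneqq\max(d-1,2)$, so that $w\leq p-1$. Following \cite{FM87,Kat87}, we construct divided Frobenius maps
\[
\varphi_i\colon\Fil^i\cK_m^{(j)}\to\cK_m^{(j+1)}\qquad(0\leq i\leq w).
\]
Locally, write $I_{m+1}=(p^{m+1},f_1,\ldots,f_c)$, and define $\Fil^i_f\cK^{(j)}$ by means of the ideals $J_f^{[b]}$. We have $\varphi(f_l)\in p\cD$ and $\varphi(\Omega^1)\subseteq p\Omega^1$. By \eqref{eq:factorial}, the map $\varphi$ is divisible by $p^i$ on $\Fil^i_f\cK^{(j)}$, and we let $\varphi_i$ be the reduction of $\varphi/p^i$ modulo $p^m$. For any elements $g_l\in(f)$ and exponents with $\sum n_l\geq b$, where $b\leq p-1$, we have
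\[
p^{-b}\varphi\Big(\prod_lg_l^{[n_l]}\Big)=\frac{p^{\sum n_l-b}}{\prod n_l!}\prod_l\Big(\frac{\varphi(g_l)}{p}\Big)^{n_l}.
\]
Modulo $p^m$, this depends only on the $g_l$ modulo $p^{m+1}$. Hence $\varphi_i$ is independent of the choice of the $f_l$, and the local maps glue. By construction, $\varphi_{i-1}=p\varphi_i$ on $\Fil^i$.

Let $\cM^{(j)}$ be the cone of
\[
\theta\colon\bigoplus_{i=1}^w\Fil^i\cK_m^{(j)}\to\bigoplus_{i=0}^w\Fil^i\cK_m^{(j)},
\]
where $\theta$ sends $x\in\Fil^i$ to $(x,-px)\in\Fil^{i-1}\oplus\Fil^i$. The $\varphi_i$ induce a semilinear map $\cM^{(j)}\to\cK_m^{(j+1)}$.

\begin{claim}\label{claim:injective}
The map $H^{d-1}(\cM^{(j)})\to H^{d-1}(\cK_m^{(j+1)})$ is injective.
\end{claim}

Let us first deduce the theorem. Set $\ell_j\coloneqq\length H^{d-1}(\cK_m^{(j)})$, and consider the exact sequence
\[
0\to\coker H^{d-1}(\theta)\to H^{d-1}(\cM^{(j)})\to\ker H^d(\theta)\to0.
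\]
The source and the target of $H^{d-1}(\theta)$ have finite lengths which differ by $\ell_j$. Thus the cokernel has length at least $\ell_j$, and the claim gives
\[
\ell_j+\length\ker H^d(\theta)\leq\ell_{j+1}.
\]
Summing over $j\in\bZ/e$, we find that $H^d(\theta)$ is injective.

If $H^d(\Fil^i\cK_m)\to H^d(\Fil^{i-1}\cK_m)$ had a nonzero kernel for some $1\leq i\leq w$, then this kernel would contain a nonzero element killed by $p$, and hence by $\theta$. Therefore $H^d(\Fil^2\cK_m)\to H^d(\cK_m)$ is injective, and so $H^{d-1}(\cK_m)\to H^{d-1}(\cK_m/\Fil^2)$ is surjective. Finally,
\[
\cK_m/\Fil^2=\big[\cN|_{X_m^{[1]}}\to\cN\otimes\Omega^1|_{X_m}\big],
\]
and the second term has no cohomology in degree $d-1$ by \eqref{eq:vanishing} and d\'evissage. This gives the theorem.

It remains to prove Claim \ref{claim:injective}. Both complexes have $W_m$-flat terms. By d\'evissage, it suffices to show that $H^{d-1}(\cQ)=0$, where $\cQ$ is defined by the exact triangle
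\[
\cQ\to\cM^{(j)}/p\to\cK_1^{(j+1)}\xrightarrow{+1}.
\]
Modulo $p$, the map $\theta$ is a direct sum of inclusions, and so
\[
\cM^{(j)}/p\simeq\bigoplus_{i<w}\gr^i\cK_1^{(j)}\oplus\Fil^w\cK_1^{(j)}.
\]
Thus \eqref{eq:depth} gives $H^{d-1}_\Sigma(\cQ)=0$.

By \eqref{eq:Poincare}, the sheaf $\cH^i(\cM^{(j)}/p)|_U$ equals $\cN^{(j)}|_U\otimes\Omega^i_U(\log D)$ for $i<w$, and it is the subsheaf of closed forms for $i=w$. If $x$ is a local unit on $P$ or an equation of some $E_l$, then $\varphi(x)=x^p(1+pu)$, whence
\[
p^{-1}\varphi(\dlog x)\equiv\dlog x+du\pmod p.
\]
It follows that for $i\leq w$ the induced map to $\cH^i(\cK_1^{(j+1)})|_U$ is the inverse Cartier operator of Lemma \ref{lem:Cartier}. It is therefore bijective for $i<w$ and injective for $i=w$. Hence $\cH^i(\cQ)|_U=0$ for $i\leq w$. As $w\geq d-1$, we get $H^{d-1}(U,\cQ)=0$, and so $H^{d-1}(\cQ)=0$.
\end{proof}

\section{Lifting to the Witt vectors}

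\subsection{Lifts from linear functionals}
In this subsection, we reduce the construction of lifts to the extension of linear maps.

\begin{definition}
An \emph{orientation} of a lift $X_n$ is a $W$-linear map
\[
t_n\colon H^d(\cN|_{X_n})\to W_n
\]
which reduces modulo $p$ to $t_1$. For $z\in H^d(\cK)$, we write $t_n(z)$ for the value of $t_n$ on the restriction of $z$.
\end{definition}

Given a lift $X_n$, set
\[
\cE_n\coloneqq\cO_P/(pI_n+I_n^2)\qquad\text{and}\qquad\cI_n\coloneqq I_n/(pI_n+I_n^2).
\]
Locally, $pI_n+I_n^2=(p^{n+1})+p(f)+(f)^2$. Thus $\cI_n$ is a locally free $\cO_X$-module with local basis $p^n,f_1,\ldots,f_c$. If $J_n\subseteq\cD$ is the ideal of $X_n$, then $\cE_n=\cD/(pJ_n+J_n^{[2]})$ by (D2), since $p$ is odd. Hence $\cN\otimes\cE_n$ is defined, and we have a map of short exact sequences
\begin{equation}\label{eq:diagram}
\begin{array}{ccccccccc}
0&\to&\cK&\xrightarrow{\ p\ }&\cK&\to&\cK_1&\to&0\\
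&&\downarrow&&\downarrow&&\downarrow&&\\
0&\to&\cN|_{X_n}&\xrightarrow{\ \iota\ }&\cN\otimes\cE_n&\to&\cN|_{X^{[1]}}&\to&0,
\end{array}
\end{equation}
where $\iota$ is multiplication by $p$.

\begin{lemma}\label{lem:functional}
Let $(X_n,t_n)$ be an oriented lift, and let $t\colon H^d(\cN\otimes\cE_n)\to W_{n+1}$ be a $W$-linear map such that $t\circ\iota=pt_n$. Then $(X_n,t_n)$ extends to an oriented lift $(X_{n+1},t_{n+1})$ such that $t$ factors through $t_{n+1}$.
\end{lemma}

\begin{proof}
On $H^d(\omega_X\otimes\cI_n)$, the map $t$ takes values in $p^nW_{n+1}\cong k$. By Serre duality, it equals $p^nt_1\circ H^d(1\otimes\rho)$ there, for a unique map $\rho\colon\cI_n\to\cO_X$.

Any $x\in H^d(\omega_X)$ lifts to some $\tilde x\in H^d(\cN|_{X_n})$. The image of $x$ under $p^n\colon\omega_X\to\cN\otimes\cE_n$ is $\iota(p^{n-1}\tilde x)$, which $t$ sends to $p^nt_1(x)$. Therefore $\rho(p^n)=1$. Consequently, $\ker\rho$ is an ideal of $\cE_n$ which is locally generated by the elements $f_l-p^n\rho(f_l)$, and so it defines a lift $X_{n+1}$ extending $X_n$.

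The map $t$ vanishes on the image of $H^d(\omega_X\otimes\ker\rho)$. Since $H^d$ is right exact, $t$ factors through a map $t_{n+1}$ on $H^d(\cN|_{X_{n+1}})$. The identity $t\circ\iota=pt_n$ shows that $t_{n+1}$ reduces to $t_n$.
\end{proof}

\begin{lemma}\label{lem:W2}
There exists an oriented lift $(X_2,t_2)$ such that $t_2(z)=0$ for every torsion class $z\in H^d(\cK)$.
\end{lemma}

\begin{proof}
The complex $\cG\coloneqq[\cN\otimes\cE_1\to\omega_X\otimes\Omega^1|_X]$ is the quotient of $\cK$ by
\[
\big[J_1^{[2]}\cN\to J_1\cN\otimes\Omega^1\to\cN\otimes\Omega^2\to\cdots\big].
\]
On this subcomplex $\varphi$ is divisible by $p^2$. Hence $\Phi\colon\cK_2\to\cK_2$ factors through $\cG$. Moreover, $H^d(\cG)\to H^d(\cN\otimes\cE_1)$ is injective by \eqref{eq:vanishing}. By Proposition \ref{prop:trace}(2), it follows that $\tau_2$ vanishes on the kernel of
\[
H^d(\cK_2)\to H^d(\cN\otimes\cE_1).
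\]
As $W_2$ is self-injective, $\tau_2$ factors through a map $t\colon H^d(\cN\otimes\cE_1)\to W_2$. Parts (1) and (3) of Proposition \ref{prop:trace} give $t\circ\iota=pt_1$. Lemma \ref{lem:functional} now yields $(X_2,t_2)$ with $t_2(z)=\tau(z)\bmod p^2$ for all $z\in H^d(\cK)$, and $\tau$ kills torsion.
\end{proof}

\subsection{Proof of the main theorem}\label{ss:proofA}
Consider the finite-dimensional vector space
\[
V\coloneqq H^{d-1}(\cN|_{X^{[1]}}),
\]
and let $V_m\subseteq V$ be the image of $H^{d-1}(\cK_m)$. Theorem \ref{thm:degeneration}, applied to $X_2$, shows that
\[
V=V_1\supseteq V_2\supseteq\cdots.
\]
Choose a basis $\{y_\alpha\}$ of $V$ such that each $V_m$ is spanned by a subset of it. Let $m_\alpha\in\{1,2,\ldots,\infty\}$ be the supremum of the $m$ with $y_\alpha\in V_m$.

Denote by $\beta_m\colon H^{d-1}(\cK_m)\to H^d(\cK)$ the connecting map of
\[
0\to\cK\xrightarrow{p^m}\cK\to\cK_m\to0.
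\]
Its image consists of torsion classes. When $m_\alpha<\infty$, choose $\tilde y_\alpha\in H^{d-1}(\cK_{m_\alpha})$ mapping to $y_\alpha$, and set
\[
z_\alpha\coloneqq\beta_{m_\alpha}(\tilde y_\alpha)\in H^d(\cK).
\]
None of these data depends on a lift of $X$. For $1\leq s\leq\infty$, consider the following condition:
\begin{itemize}
\item[$(\mathrm I_s)$] the $z_\alpha$ with $m_\alpha<s$ have linearly independent images in $H^d(\cN|_{X^{[1]}})$.
\end{itemize}

\begin{lemma}\label{lem:independent}
Let $1\leq s<\infty$. If $X$ has a lift $X_{s+1}$, then $(\mathrm I_s)$ holds.
\end{lemma}

\begin{proof}
Suppose that a nonempty sum $\sum c_\alpha z_\alpha$, with $c_\alpha\in W^\times$ and $m_\alpha<s$, has zero image. Let $m$ be the largest $m_\alpha$ which occurs. Using the maps $p^{m-m_\alpha}\colon\cK_{m_\alpha}\to\cK_m$, set
\[
x\coloneqq\sum c_\alpha p^{m-m_\alpha}\tilde y_\alpha\in H^{d-1}(\cK_m).
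\]
Then $\beta_m(x)=\sum c_\alpha z_\alpha$. The image of $x$ in $V$ is $y\coloneqq\sum_{m_\alpha=m}c_\alpha y_\alpha$, which does not lie in $V_{m+1}$.

Take the reductions of $X_{s+1}$, and consider the exact sequence
\[
0\to\cN|_{X^{[1]}}\xrightarrow{p^m}\cN|_{X_{m+1}^{[1]}}\to\cN|_{X_m^{[1]}}\to0.
\]
Its connecting map sends the restriction of $x$ to the image of $\beta_m(x)$, which is zero. Hence $y$ lifts to $H^{d-1}(\cN|_{X_{m+1}^{[1]}})$. Since $m+2\leq s+1$, Theorem \ref{thm:degeneration} shows that $H^{d-1}(\cK_{m+1})$ surjects onto this group. Thus $y\in V_{m+1}$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:step}
Let $1\leq s\leq\infty$ and assume $(\mathrm I_s)$. Then the pair $(X_2,t_2)$ of Lemma \ref{lem:W2} extends to a compatible system of oriented lifts $(X_n,t_n)$, indexed by the integers $2\leq n\leq s+2$, such that $t_n(z_\alpha)=0$ whenever $m_\alpha<s$.
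\end{proposition}

\begin{proof}
The classes $z_\alpha$ are torsion, so $t_2(z_\alpha)=0$. Suppose that $(X_n,t_n)$ has been constructed for some $2\leq n\leq s+1$. The lower row of \eqref{eq:diagram} gives an exact sequence
\[
V\xrightarrow{\partial}H^d(\cN|_{X_n})\xrightarrow{\iota}H^d(\cN\otimes\cE_n)\to H^d(\cN|_{X^{[1]}})\to0.
\]

We first show that $t_n\circ\partial=0$. If $y\in V$ is the image of $\tilde y\in H^{d-1}(\cK_m)$, then \eqref{eq:diagram} yields
\begin{equation}\label{eq:obstruction}
t_n(\partial y)=p^{m-1}t_n(\beta_m(\tilde y)).
\end{equation}
There are three cases.
\begin{itemize}
\item If $m_\alpha<s$, then $t_n(\partial y_\alpha)=p^{m_\alpha-1}t_n(z_\alpha)=0$.
\item If $s<\infty$ and $m_\alpha\geq s$, we apply \eqref{eq:obstruction} with $m=s$. As $t_n$ extends $t_2$, its value on a torsion class is divisible by $p^2$. Hence $t_n(\partial y_\alpha)\in p^{s+1}W_n=0$.
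\item If $s=m_\alpha=\infty$, then \eqref{eq:obstruction} with $m=n+1$ gives $t_n(\partial y_\alpha)=0$.
\end{itemize}

Consequently, the formula $t\circ\iota=pt_n$ defines a map $t\colon\operatorname{im}(\iota)\to W_{n+1}$. We extend it to
\[
\operatorname{im}(\iota)+\sum_{m_\alpha<s}Wz_\alpha\subseteq H^d(\cN\otimes\cE_n)
\]
by setting $t(z_\alpha)=0$. This is well defined. Indeed, if $\sum c_\alpha z_\alpha\in\operatorname{im}(\iota)$, then $(\mathrm I_s)$ implies that $c_\alpha=pc'_\alpha$ for all $\alpha$. The sum therefore equals $\iota(\sum c'_\alpha z_\alpha|_{X_n})$, on which $t$ takes the value $p\sum c'_\alpha t_n(z_\alpha)=0$.

Since $W_{n+1}$ is self-injective, $t$ extends to all of $H^d(\cN\otimes\cE_n)$. Lemma \ref{lem:functional} provides the required pair $(X_{n+1},t_{n+1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:W2}, the variety $X$ has a lift over $W_2$. If it has a lift over $W_{s+1}$, then Lemma \ref{lem:independent} and Proposition \ref{prop:step} produce a lift over $W_{s+2}$. Hence $X$ has a lift over every $W_n$, although these lifts need not be compatible.

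By Lemma \ref{lem:independent}, Condition $(\mathrm I_s)$ holds for every finite $s$, and so $(\mathrm I_\infty)$ holds. Proposition \ref{prop:step} with $s=\infty$ now gives a compatible system of lifts $X_n\subseteq P_n$. By Grothendieck's existence theorem, it comes from a closed subscheme $\mathcal X\subseteq P$ which is proper and flat over $W$. It is projective, because $P$ is quasi-projective. The restriction $E_i|_{\mathcal X}$ is a relative effective Cartier divisor lifting $D_i$. The given line bundles extend, since we arranged in Subsection \ref{ss:construction} that they are integral combinations of the $D_i$.
\end{proof}

\begin{remark}
On a smooth surface, any finite collection of distinct prime divisors is almost snc. Thus, for odd $p$, Theorem \ref{thm:A} lifts every smooth projective $F$-split surface together with any finite set of curves on it, without using the classification of surfaces (cf.\ \cite{BBKW24}). The theorem does not assert that the singularities of $X$ or of $D$ are preserved in the lift.
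\end{remark}

\subsection{Applications}\label{ss:applications}

\begin{proof}[Proof of Theorem \ref{thm:B}]
In each case we exhibit a splitting to which Theorem \ref{thm:A} applies.

In Case (1), the divisor of any splitting is effective and numerically trivial, and hence zero.

In Case (2), choose $q=p^e$ such that $\omega_X^{1-q}$ is very ample. A general section is a multiple of a splitting. Its divisor avoids the singular points of $X$ and is smooth by Bertini's theorem.

In Case (3), let $s\in H^0(\omega_X^{-1})$ define $D$. As $H^d(\cO_X)=H^0(\omega_X)^\vee=0$, the Frobenius-equivariant map
\[
H^{d-1}(\cO_D)\to H^d(\cO_X(-D))\cong H^d(\omega_X)
\]
is surjective. Frobenius is bijective on the source, since $D$ is $F$-split. Thus it is bijective on the target, where it is induced by $\nu\mapsto s^{p-1}\nu^p$. By duality, $s^{p-1}$ is a multiple of a splitting, and its divisor is $(p-1)D$.
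\end{proof}

General members of base point free linear systems can be very singular in characteristic $p$. On an $F$-split threefold, we have the following substitute for Bertini's theorem.

\begin{lemma}\label{lem:Bertini}
Let $X$ be a normal projective $F$-split threefold with isolated singularities, and let $f\colon X\to Y\subseteq\bP^N$ be a morphism to a projective variety with $f_*\cO_X=\cO_Y$. Then $f^*H$ is smooth away from a finite set for a general hyperplane $H$.
\end{lemma}

\begin{proof}
Let $\psi\colon F_*\cO_X\to\cO_X$ be a splitting. It extends to $k(X)$. Since $f_*\cO_X=\cO_Y$, it preserves $k(Y)$ and all the local rings of $Y$.

We first check that $k(X)/k(Y)$ is separable. Suppose that $\sum c_ia_i^p=0$, where $a_i\in k(X)$ and the $c_i\in k(Y)$ are linearly independent over $k(Y)^p$. Every $p^{-1}$-linear endomorphism of $k(Y)$ has the form $\psi(g\,\cdot\,)$ with $g\in k(Y)$. Given $j$, we may therefore choose $g$ with $\psi(gc_i)=\delta_{ij}$. Applying $\psi(g\,\cdot\,)$ to the relation gives $a_j=0$, as required.

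Thus $f$ restricts to a smooth morphism from a dense open subset $X^\circ\subseteq X$ to the smooth locus of $Y$, and $f^*H$ is smooth on $X^\circ$ by Bertini's theorem on $Y$. A general $f^*H$ meets any fixed curve in a finite set and avoids any fixed fibre. It therefore remains to treat a dense open subset of each prime divisor $S\subseteq X\smallsetminus X^\circ$ with $\dim f(S)>0$.

Let $\eta$ be the generic point of $S$, let $x\in\cO_{X,\eta}$ be a uniformiser, and set $\xi\coloneqq f(\eta)$. Choose $t\in\cO_{Y,\xi}$ whose residue is not a $p$-th power in $k(\xi)$. We claim that $dt\neq0$ in $\Omega_X^1\otimes k(\eta)$. Otherwise, as $k$ is perfect, there exists $a\in\cO_{X,\eta}$ with $a^p-t\in(x^2)$. Since $2(p-1)\geq p$, we get
\[
\sum_{i=0}^{p-1}\psi(t^{p-1-i})\,a^i=\psi\big((a^p-t)^{p-1}\big)\in(x).
\]
Hence the residue of $a$ satisfies a monic equation of degree $p-1$ over $k(\xi)$. This is impossible, because it is a $p$-th root of the residue of $t$.

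By the claim, the differential of $X\to\bP^N$ is nonzero at every point of a dense open subset $S^\circ\subseteq S$ of the smooth locus of $X$. For each such point, the hyperplanes $H$ for which $f^*H$ is singular there form a linear subspace of codimension at least two. As $\dim S=2$, a general $f^*H$ has only finitely many singular points on $S^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $f\colon X\to Y$ be the Stein factorisation of the morphism defined by $|-mK_X|$, so that $\omega_X^{-m}\cong f^*M$ with $M$ ample. Since $p\nmid m$, we can choose $q=p^e$ such that $m$ divides $q-1$ and $M^{(q-1)/m}$ is very ample. Every section of $\omega_X^{1-q}$ is pulled back from $Y$. A general one is a multiple of a splitting, and by Lemma \ref{lem:Bertini} its divisor is smooth away from a finite set. As $p\geq3=\dim X$, Theorem \ref{thm:A} applies.
\end{proof}

\end{document}
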